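# Separation bubbles for the steady Prandtl equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the steady Prandtl equations that separate from the wall, recirculate along closed streamlines, and reattach. In fact, every smooth function is the wall shear of a smooth solution. The underlying result is that the Prandtl system with prescribed wall shear is well posed through separation and reattachment, near any nondegenerate solution without backflow. No orthogonality conditions are needed.

## 1. Introduction

The steady Prandtl system in $y>0$ is

$$uu_x+vu_y-u_{yy}=-p'(x),\qquad u_x+v_y=0,\qquad u|_{y=0}=v|_{y=0}=0,\qquad u|_{y=\infty}=u_E(x),\tag{P}$$

with $p'=-u_Eu_E'$. The flow separates where the wall shear $\tau(x)=u_y(x,0)$ reaches zero. Beyond that point $u$ is expected to change sign, and (P) becomes a forward-backward problem.

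### Previous results

*Before separation.* Oleinik proved local well-posedness for $\tau>0$ [OS]. For prescribed pressure, Goldstein [G] predicted the singularity $\tau\sim C\sqrt{x_*-x}$, and Dalibard and Masmoudi [DM] proved that it occurs; see also [SWZ]. Duong, Ghoul, Iyer and Maekawa [DGIM] recently obtained all the rates $(x_*-x)^{\ell/2}$. These solutions stop at $x_*$.

*After separation.* Dalibard, Marbach and Rax solved the model $uu_x-u_{yy}=f$ near $u=y$ [DMR1]. They also solved (P) in a strip around a curve $\{u=0\}$ [DMR2]. Iyer and Masmoudi [IM1, IM2] constructed solutions of (P) near the reversed Falkner–Skan flows. In these results on (P) the curve $\{u=0\}$ stays away from the wall, and regularity requires orthogonality conditions on the data. Qualitative conditions for reattachment are studied in [Kh].

*Through separation.* Catherall and Mangler [CM] observed numerically in 1966 that the singularity can disappear if the pressure is treated as an unknown. Regular bubbles have since been computed with prescribed displacement thickness or wall shear [KS, C]. To my knowledge, there has been no proof that a smooth solution of (P) with $u_E>0$ can pass from attached to reversed flow.

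### Results

A *flow* on a compact interval $I$ is a function $u\in C^\infty(I\times[0,\infty))$ such that:

- $u(x,0)=0$;
- for some $c>0$, $u_y$ and all its derivatives are $O(e^{-cy})$;
- $u_E(x):=u(x,\infty)>0$.

A flow determines $\psi=\int_0^yu$, $v=-\psi_x$ and $p'=-u_Eu_E'$. A *smooth solution* is a flow satisfying (P). For a smooth solution, $p'=u_{yy}(x,0)$.

**Theorem 1 (bubbles).** *Every $\tau\in C^\infty([0,L])$ is the wall shear of a smooth solution on $[0,L]$ with $p'>0$ and*
$$\{\psi<0\}=\{0<y<h(x)\},$$
*where $h\ge0$ is continuous and is positive exactly where $\tau<0$.*

*Suppose $\tau<0$ on $(x_s,x_r)$ and $\tau(x_s)=\tau(x_r)=0$. Then the graph of $h$ over $[x_s,x_r]$ is a smooth streamline that leaves the wall at $x_s$ and returns to it at $x_r$, with slope $-3\tau'/p'$ at both points. Under it, almost every level set of $\psi$ is a union of closed streamlines.*

Call the profile $u(x,\cdot)$ *forward* if $u(x,y)>0$ for $y>0$, and either $\tau(x)>0$ or $u_{yy}(x,0)>0$. Zero wall shear is allowed, and monotonicity is not required.

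We describe a flow by its rescaled vorticity
$$\omega(x,y)=u_y\big(x,\,y/u_E(x)\big).$$
Put $\mathcal H^j=e^{-\kappa y}H^j(\mathbb R_+)$, $\mathcal H=\mathcal H^0$ and $\mathcal H^\infty=\bigcap_j\mathcal H^j$. For small $\kappa>0$ we have $\omega\in C^\infty(I;\mathcal H^\infty)$. Set
$$\|\omega\|_*=\sup_x\big(\|\omega(x)\|_{\mathcal H^3}+\|\omega_x(x)\|_{\mathcal H^1}\big).$$

**Theorem 2 (well-posedness through separation).** *Let $u_0$ be a smooth solution on $[0,L]$ whose profiles are all forward, with wall shear $\tau_0\geq 0$ and vorticity $\omega_0$. There are $\varepsilon,r,C>0$ with the following properties.*

*(a) Let $\tau$ be smooth, with $\|\tau-\tau_0\|_{C^3}\le\varepsilon$ and $\tau-\tau_0$ vanishing to infinite order at $0$. There is a smooth solution on $[0,L]$ with wall shear $\tau$, inflow $u(0,\cdot)=u_0(0,\cdot)$, and $\|\omega-\omega_0\|_*\le C\|\tau-\tau_0\|_{C^3}\le r$.*

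*(b) If two smooth solutions $\omega,\tilde\omega$ lie within $\|\cdot\|_*$-distance $r$ of $\omega_0$, and $\tau(L)\ge0$, then*
$$\|\tilde\omega-\omega\|_{L^2(0,L;\mathcal H^1)}\le C\big(\|\tilde\tau-\tau\|_{H^1}+\|\tilde\omega(0)-\omega(0)\|_{\mathcal H^1}\big).$$
*In particular, the solution in (a) and its pressure gradient are unique in this ball when $\tau(L)\ge0$.*

Here $\tau$ may change sign any number of times, with zeros of any order.

**Theorem 3 (continuation).** *Let $u$ be a smooth solution on $[-1,0]$ with $\tau(0)=0$, $p'(0)>0$ and $u(0,y)>0$ for $y>0$. For every smooth extension of $\tau$ to $x>0$, there is $\eta>0$ such that $u$ extends to a smooth solution on $[-1,\eta]$ with that wall shear.*

**Scope.** The pressure is an output of these theorems, so they do not continue a solution that already has a Goldstein singularity. The bubbles are thin compared with the boundary layer. Uniqueness is not claimed when fluid enters through the outlet.

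### Method

Where $\{u=0\}$ meets the wall, the profile is close to a parabola $Ay+y^2/2$, with $A$ passing through zero. However small $A<0$ is, the reversed layer matters at $x$-frequencies of order $A^{-4}$ and higher.

Section 3 shows that these parabolas have no neutral mode at any frequency. Section 4 deduces a resolvent estimate that is uniform across $A=0$ and gains $1/8$ of an $x$-derivative. This gain suffices to handle variable coefficients (Section 5) and the nonlinearity (Section 6).

The unknowns $G$ and $Z$ below are linearized von Mises and Crocco unknowns. Such unknowns are used in [AWXY, MW] and, for reversed flow, in [IM1]. The parametrix in Section 5 is in the spirit of [KT].

## 2. Reformulation

For $\omega,w\in\mathcal H$ write
$$U=\int_0^y\omega,\quad \Psi=\int_0^yU,\quad E=\int_0^\infty\omega,\qquad \phi=\int_0^y(y-t)w(t)\,dt,\quad m=\int_0^\infty w .$$
For a flow, $E=u_E^2$ and $\psi(x,y)=E^{-1}\Psi(x,E^{1/2}y)$. Conversely, this formula defines a flow for any $\omega\in C^\infty(I;\mathcal H^\infty)$ with $E>0$. Its wall shear is $\omega(x,0)$. Substitution turns (P) into

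$$\mathcal N(\omega):=\mathcal B(\omega)\omega_x-\omega_y=0,\tag{2.1}$$

where, with $\Phi=\phi-m\Psi/E$,

$$\begin{aligned}E^{3/2}\mathcal B(\omega)w&=U\phi'-U'\phi+\frac mE\Big(\Psi U'-\frac{U^2}2-\frac{E^2}2\Big)\\&=U(\phi'-m)-\omega\Phi-\frac m{2E}(U-E)^2.\end{aligned}\tag{2.2}$$

The operator $\int_y^\infty$ maps $\mathcal H^j$ to $\mathcal H^{j+1}$. Also $\Phi$ is bounded, since $\Phi'=(\phi'-m)-m(U-E)/E$. The second line of (2.2) therefore shows that

$$\mathcal B:\{\omega\in\mathcal H^j:E>0\}\to\mathscr L\big(\mathcal H^{\max(j-1,0)},\mathcal H^j\big)\quad\text{is smooth.}\tag{2.3}$$

Its derivatives are bounded where $\|\omega\|_{\mathcal H^j}$ and $1/E$ are bounded.

Fix $\kappa>0$ and $y_0\in(0,1]$. Let $\mathcal P_M$ be the set of real $\omega$ such that:

- $\|\omega\|_{\mathcal H^3}\le M$, and $U\ge1/M$ on $[y_0,\infty)$;
- either $U'\ge1/M$ throughout $[0,y_0]$, or $U''\ge1/M$ throughout $[0,y_0]$.

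A set of forward profiles that is compact in $\mathcal H^3$ lies in $\mathcal P_M$ for suitable $y_0$ and $M$. A uniform $\mathcal H^3$-neighbourhood of $\mathcal P_M$ lies in $\mathcal P_{2M}$.

We write $V=\{w\in\mathcal H^1:w(0)=0\}$ and $A_-=\max(-A,0)$. The unweighted $L^2(\mathbb R_+)$ norm is $\|\cdot\|$. In Sections 4 and 5, constants depend only on $M,\kappa,y_0$.

## 3. Parabolic profiles have no neutral mode

**Lemma 3.1.** *Let $U(t)=at+ct^2/2$ with $a\in\mathbb R$ and $c>0$. Let $\mu\ne0$ satisfy $\operatorname{Re}\mu\ge0$, with $\operatorname{Re}\mu=0$ if $a<0$. If $G\in L^2(\mathbb R_+)$ and*
$$G''=\mu(UG+Z),\qquad Z'=U'G,\qquad G'(0)=Z(0)=0,\tag{3.1}$$
*then $G=0$.*

**Proof.** Rescale so that $c=1$, and use the variable $y=t+a\ge a$. Then $U=(y^2-a^2)/2$ and $Z'=yG$, so $Z=O(y^{3/2})$ at infinity.

Suppose $G\not\equiv0$, and normalize $G(a)=1$. By (3.1), the quantity $\mu UZ-yG'+G$ is constant, hence equal to $1$. Equivalently,
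$$y^2(y^{-2}Z')'=\mu UZ-1\qquad(y\ne0).\tag{3.2}$$

**The case $a\ge0$.** While $Z\ne0$, (3.2) gives $(y^{-2}|Z|')'\ge-y^{-2}$. So $y^{-2}(|Z|'-y)$ is nondecreasing. It tends to $0$ as $y\downarrow a$; for $a=0$, use $G=1+O(y^4)$. Hence $|Z|'\ge y$ for all $y>a$, which contradicts $Z=O(y^{3/2})$.

**The case $a<0$.** By scaling and conjugation, take $a=-1$ and $\mu=ik$ with $k>0$. If $z=\rho e^{i\theta}$ solves
$$(y^{-j}z')'=ikUy^{-j}z\qquad(j=0\text{ or }2,\ y>0),\tag{3.3}$$
then, where $z\neq0$,
$$(y^{-j}\rho')'=y^{-j}\rho\theta'^2\ge0,\qquad (y^{-j}\rho^2\theta')'=kUy^{-j}\rho^2.\tag{3.4}$$

*Step 1: the forward region $y>1$.* For $R>1$, let $X\not\equiv0$ solve (3.3) with $j=2$ and $X(R)=0$. By (3.4), $y^{-2}|X|'\le-R^{-2}|X'(R)|$ on $[1,R)$. We may thus normalize $X(1)=1$, and then
$$|X|\le1,\qquad R^{-2}|X'(R)|\le \frac3{R^3-1}.$$
The number
$$n=-X'(1)=\int_1^Ry^{-2}\big(|X'|^2+ikU|X|^2\big)$$
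lies in the closed first quadrant. Green's identity for (3.2) gives
$$|G(1)+nZ(1)|=\Big|\int_1^Ry^{-2}X-R^{-2}X'(R)Z(R)\Big|\le1+O(R^{-3/2}).\tag{3.5}$$

*Step 2: two special solutions.* Let $z=y^{j+1}(1+O(y^2))$ solve (3.3) on $(0,1]$, with $\theta(0+)=0$. By (3.4), $\rho$ is a convex function of $y^{j+1}$. So $\rho/y^{j+1}$ is nondecreasing and at least $1$. Since $-\frac12\le U\le0$ here,
$$0\ge\theta'(y)=\frac{ky^j}{\rho(y)^2}\int_0^yUt^{-j}\rho^2\,dt\ge-\frac{ky}{2(j+3)}.$$
Call this solution $P$ when $j=0$ and $Q$ when $j=2$. Put
$$c_0=P(1)+\int_0^1yP\,dy,\qquad \varpi=Q'(1)/Q(1).$$
We have $|P(y)|\le y|P(1)|$, and therefore
$$|c_0|\ge\tfrac23,\qquad |Q(1)|\ge1,\qquad \operatorname{Re}\varpi\ge3,\qquad \operatorname{Im}\varpi\ge-\tfrac k{10}.\tag{3.6}$$
Moreover $\arg P\in[-\frac k{12},0]$ and $\arg Q\in[-\frac k{20},0]$ on $(0,1]$.

*Step 3: the reversed region $|y|<1$.* Set $\xi=yZ-2G'/\mu$. Then $\xi'=G-Z$, and the first integral gives
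$$\xi''=\mu U\xi-y,\qquad \xi(-1)=0,\qquad\xi'(-1)=1.$$
Take the Wronskian with the odd extension of $P$ on $[-1,0]$. This gives $\xi(0)=c_0$, that is, $G'(0)=-\mu c_0/2$.

Equation (3.2) is invariant under $y\mapsto-y$. So $Z(y)-Z(-y)$ solves (3.3) with $j=2$. It equals $\frac23G'(0)y^3+O(y^5)$, and hence equals $-\frac\mu3c_0Q(y)$. Since $Z(-1)=0$ and $G(-1)=1$, we get
$$G(1)+nZ(1)=1+T,\qquad T=-\frac{ik}3\,c_0\,Q(1)\,(\varpi+n).$$

By (3.6), $|T|\ge2k/3$. We claim that $\operatorname{Re}T\ge-k|T|/6$. This is trivial for $k\ge6$. For $k<6$, we have $\arg c_0\in[-\frac k{12},0]$ and $\arg(\varpi+n)\in[-\frac k{30},\frac\pi2]$. As $\frac1{12}+\frac1{20}+\frac1{30}=\frac16$, it follows that $\arg T\in[-\frac\pi2-\frac k6,0]$, which proves the claim.

Consequently
$$|1+T|^2\ge1+|T|\big(|T|-k/3\big)\ge1+2k^2/9$$
for every $R$. This contradicts (3.5) as $R\to\infty$. ∎

## 4. A uniform resolvent estimate

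**Proposition 4.1.** *There are $\varepsilon_0,C>0$ with the following property. Let $\omega\in\mathcal P_M$ and $A=\omega(0)$, and suppose*
$$\operatorname{Re}\lambda\ge1/\varepsilon_0,\qquad A_-^4\operatorname{Re}\lambda\le\varepsilon_0.\tag{4.1}$$
*Then $\lambda\mathcal B(\omega)-\partial_y:V\to\mathcal H$ is invertible, and*
$$\|w\|_V+|\lambda|^{1/8}\|w\|_{\mathcal H}\le C\|\lambda\mathcal B(\omega)w-w'\|_{\mathcal H}.$$

Throughout this section we assume (4.1) with $\varepsilon_0$ small. In particular, $A_-$ is small.

### 4.1. Scales

The functions $U',U'',U'''$ are $O(e^{-\kappa y})$. If $A\ge0$, then $U>0$ on $(0,\infty)$. If $A<0$, then $U$ is uniformly convex on $[0,y_0]$ and has exactly one positive zero $y_c\asymp|A|$.

Put $\hat y=\min(y,1)$ and $\varrho=\min(1,\operatorname{dist}(y,\{U=0\}))$. In all cases
$$|U|\asymp\varrho(\varrho+|A|),\qquad |U'|\le C(|A|+\hat y),\qquad U\ge-CA_-^2.\tag{4.2}$$
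Define the viscous length $d>0$, the number $b$ and the weight $\Lambda$ by
$$|\lambda|\,b\,d^3=1,\qquad b=|A|+d,\qquad \Lambda=(d^{-2}+|\lambda U|)^{1/2}.$$
Then $d\le|\lambda|^{-1/4}$. By (4.2), $|\lambda U|\le Cd^{-2}$ where $\varrho\le d$, and $|\lambda U|\ge cd^{-2}$ where $\varrho\ge d$. Moreover
$$\Lambda^2\ge c\,d^{-3}(d+\varrho),\qquad b+\hat y\le Cbd\Lambda,\qquad|\Lambda'|\le Cd^{-2}.\tag{4.3}$$
For the second inequality, use $\hat y\le C(|A|+|U|^{1/2})$ and $|\lambda|^{-1/2}\le bd$. The third follows from the second and $|\Lambda'|\le|\lambda U'|/\Lambda$.

### 4.2. A scalar estimate

Let $S=\lambda U-\partial_y^2$, with form $\mathfrak a(z,\zeta)=\int z'\bar\zeta'+\lambda Uz\bar\zeta$. Let $\mathcal D$ be $H^1(\mathbb R_+)$ or $H^1_0(\mathbb R_+)$.

**Lemma 4.2.** *If $z\in\mathcal D$ and $\mathfrak a(z,\zeta)=\int F_0\bar\zeta+F_1\bar\zeta'$ for all $\zeta\in\mathcal D$, then*
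$$\|z\|\le C\big(\|\Lambda^{-2}F_0\|+\|\Lambda^{-1}F_1\|\big).$$

**Proof.** Write $\|z\|_1=\|z'\|+\|\Lambda z\|$. Let $\chi=1$ if $A\ge0$, and $\chi=\max(-1,\min(1,(y-y_c)/d))$ otherwise. Then $\chi U\ge0$, and $\chi U=|U|$ where $\varrho\ge d$.

For any $z\in\mathcal D$, Poincaré's inequality on intervals of length $8d$ gives
$$\|\Lambda z\|^2\le C\Big(\|z'\|^2+|\lambda|\int\chi U|z|^2\Big).$$
We also have
$$|\lambda|\int\chi U|z|^2\le|\mathfrak a(z,\chi z)|+\|z'\|^2+d^{-1}\|z'\|\|z\|,$$
$$\|z'\|^2\le|\mathfrak a(z,z)|+CA_-^2\operatorname{Re}\lambda\,\|z\|^2.$$
By (4.1), $d^2A_-^2\operatorname{Re}\lambda\le\varepsilon_0^{1/2}$. Since $\|\chi z\|_1\le C\|z\|_1$, these three inequalities yield
$$\|z\|_1\le C\sup_{\|\zeta\|_1=1}|\mathfrak a(z,\zeta)|.\tag{4.4}$$

The same holds for the adjoint form, in which $\bar\lambda$ replaces $\lambda$. So $Sz=g\in L^2$ has a weak solution in $\mathcal D$, with $\|z\|_1\le Cd\|g\|$. By (4.3),
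$$|\mathfrak a(\Lambda z,\zeta)-\mathfrak a(z,\Lambda\zeta)|=\Big|\int\Lambda'(z\bar\zeta'-z'\bar\zeta)\Big|\le Cd^{-1}\|z\|_1\|\zeta\|_1.$$
Applying (4.4) to $\Lambda z$ now gives $\|\Lambda^2z\|+\|\Lambda z'\|\le C\|g\|$. This bound also holds for $S^*$. The lemma follows by testing with the solution of $S^*\zeta=z$. ∎

### 4.3. The main estimate

**Lemma 4.3.** *Let $w\in H^1_0(\mathbb R_+)$, $\phi=\int_0^y(y-t)w\,dt$ and $q\in\mathbb C$. Suppose that*
$$f:=\lambda(U\phi'-U'\phi+q)-w'\in L^2.$$
*Then $\|w'\|+|\lambda|^{1/8}(\|w\|_\infty+|q|)\le C\|f\|$.*

**Proof.** Put
$$G=w'+f=\lambda(U\phi'-U'\phi+q),\qquad \sigma=G(0)=\lambda q,\qquad Z=U'w-U''\phi'.$$
Then $G'=\lambda(Uw-U''\phi)$. So $G\in H^2$, $G'(0)=0$ and $Z\in H^1_0$. Direct computation gives
$$G''=\lambda(Uw'+Z-U'''\phi),\qquad Z'=U'w'-U'''\phi',\tag{4.5}$$
and $\lambda UZ=U'G'-U''(G-\sigma)$. Hence
$$SG=\lambda(Uf-Z+U'''\phi),\qquad SZ=U''(\sigma-2G)+(U'f+U'''\phi')'.\tag{4.6}$$
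Set
$$W=\|w\|_\infty,\qquad K=\|G\|+d^{1/2}|\sigma|+(bd)^{-1}\|Z\|+\|f\|.$$

*Step 1: estimates for $G$ and $Z$.* Apply Lemma 4.2 to $G$, with $\mathcal D=H^1$. Combine it with the trace inequality $d^{1/2}|\sigma|\le C(\|G\|+d^2\|G''\|_{L^2(0,d)})$. Since $|\lambda|d^2=(bd)^{-1}$, we get
$$\|G\|+d^{1/2}|\sigma|\le C\|\Lambda^{-2}SG\|\le C\big(\|f\|+(bd)^{-1}\|Z\|+W\|\lambda\Lambda^{-2}y^2U'''\|\big).$$
If $A\ge0$ or $y\ge2y_c$, then $|U|\ge c\hat y^2$. On $[0,2y_c]$, (4.3) gives $|\lambda|\Lambda^{-2}y^2\le CA_-/(d+\varrho)$. So the last norm is at most $C(1+A_-d^{-1/2})$.

By (4.3), we also have $\|\Lambda^{-2}U''\|\le Cd^{5/2}$ and $(|U'|+\hat y)/\Lambda\le Cbd$. Lemma 4.2 with $\mathcal D=H_0^1$ therefore gives
$$\|Z\|\le C\big(d^{5/2}|\sigma|+\|\Lambda^{-2}G\|+bd(\|f\|+W)\big).$$
Together,
$$K\le C\|f\|+C(1+A_-d^{-1/2})W+C\frac db\big(d^{1/2}|\sigma|+\|(d\Lambda)^{-2}G\|\big).\tag{4.7}$$

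*Step 2: $W\le Cd^{1/2}K$.* On $[d,1]$ put $s=b+y$ and $D=U'^2+U^2/s^2$. Then $D\asymp s^2$. This is immediate if $A\ge0$ or $y\ge y_0$. Otherwise it follows from $|U'-A|\le Cy$ and $U'-U/y\ge y/(2M)$.

Since $|U^{(j)}|\le Cs^{2-j}$ for $j\le3$, the functions $\alpha=U'/D$ and $\beta=U/(s^2D)$ satisfy
$$\alpha U'+\beta U=1,\qquad|\alpha^{(j)}|\le Cs^{-1-j},\qquad|\beta^{(j)}|\le Cs^{-2-j}\qquad(j\le2).$$

As $\|w'\|\le K$, we have $|w|\le2d^{1/2}K$ on $[0,4d]$. For $4d<y_1\le1$, choose $\chi$ supported in $[d,y_1]$, equal to $1$ on $[2d,y_1-d]$, with $|\chi^{(j)}|\le Cd^{-j}$. Then $|w(y_1)-\int\chi w'|\le Cd^{1/2}K$. By (4.5),
$$\int\chi w'=\int\Big(-\big[(\chi\alpha)'+\chi\beta\big]Z+\lambda^{-1}(\chi\beta)''G+\chi U'''(\alpha\phi'+\beta\phi)\Big).$$
Here $\|(\chi\alpha)'\|+\|\chi\beta\|\le Cd^{-1/2}b^{-1}$ and $\|(\chi\beta)''\|\le Cd^{-3/2}b^{-2}$. Therefore
$$|w(y_1)|\le Cd^{1/2}K+C\int_0^{y_1}\sup_{[0,t]}|w|\,dt.$$
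Grönwall's lemma gives $|w|\le Cd^{1/2}K$ on $[0,1]$.

For $y\ge1$ use $Uw=G'/\lambda+U''\phi$. By (4.5),
$$\|G'\|_\infty\le C\|G\|^{1/4}\|G''\|^{3/4}\le C|\lambda|^{3/4}(K+W).$$
Also $|\lambda|^{-1/4}\le Cd^{1/2}$. So for all $y$,
$$|w(y)|\le Cd^{1/2}(K+W)+Cye^{-\kappa y}\int_0^y|w|.$$
Grönwall's lemma gives $W\le Cd^{1/2}(K+W)$, and the claim follows because $d$ is small.

Since $d$ and $A_-$ are small, we can now absorb the $W$ term in (4.7):
$$K\le C\|f\|+C\frac db\big(d^{1/2}|\sigma|+\|(d\Lambda)^{-2}G\|\big).\tag{4.8}$$

*Step 3: $K\le C\|f\|$.* Suppose this fails for every choice of $\varepsilon_0$ and $C$. Then there is a sequence along which
$$K=1,\qquad \|f\|\to0,\qquad d\to0,\qquad A_-^4\operatorname{Re}\lambda\to0.$$
By (4.8), $d/b$ is bounded below. So $A=O(d)$, and hence $U''(0)\ge1/M$.

Along a subsequence, $\lambda d^4\to\mu\ne0$ and $d^{-2}U(dt)\to at+ct^2/2$ in $C^2_{\rm loc}$. The limits satisfy $c>0$, $\operatorname{Re}\mu\ge0$ and $a_-^4\operatorname{Re}\mu=0$.

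By (4.5) and Step 2, the functions $d^{1/2}G(dt)$ and $d^{-3/2}Z(dt)$ are bounded in $L^2\cap H^2_{\rm loc}([0,\infty))$ and $L^2\cap H^1_{\rm loc}([0,\infty))$, respectively. In the rescaled equations (4.5), the terms containing $U'''$ are $O(d)$ on compact sets. So any limit solves (3.1), and vanishes by Lemma 3.1.

Thus $d^{1/2}G(dt)\to0$ locally uniformly, and in particular $d^{1/2}\sigma\to0$. Since $(d\Lambda)^{-2}\le C/(1+\varrho/d)$, also $\|(d\Lambda)^{-2}G\|\to0$. This contradicts (4.8).

Finally $\|w'\|\le K$, $W\le Cd^{1/2}K$ and $|q|\le bd^{5/2}K$, while $d^{1/2}\le|\lambda|^{-1/8}$. ∎

### 4.4. Proof of Proposition 4.1

Let $w\in V$ and $f=\lambda\mathcal B(\omega)w-w'$. Put $\tilde\lambda=E^{-3/2}\lambda$ and $\xi=E^{3/2}\mathcal B(\omega)w$, so that $\tilde\lambda\xi=w'+f$. Since $E\asymp1$, Lemma 4.3 applies to $\tilde\lambda$ after decreasing $\varepsilon_0$.

*Unweighted bound.* Set $\tilde\phi=\phi-\frac mE(\Psi-\frac12yU)$. By (2.2),
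$$\xi=U\tilde\phi'-U'\tilde\phi-\tfrac12Em,\qquad \tilde\phi''=w+\frac m{2E}yU''.$$
Moreover $\tilde\phi$, $\tilde\phi'$ and $\tilde\phi''$ vanish at $0$. Apply Lemma 4.3 with $q=-Em/2$ and source $f-\frac m{2E}(yU'')'$. Absorbing the term in $m$, we get
$$\|w'\|+|\lambda|\|\xi\|+|\lambda|^{1/8}\|w\|_\infty\le C\|f\|.\tag{4.9}$$

*Weighted bound.* Let $I=\int(1+y)|w|$, so that $\|\Phi\|_{W^{1,\infty}}\le CI$. From (2.2), $\xi'=Uw-U''\Phi$. Hence
$$\tilde\lambda U\xi-\xi''=Uf-U'w+(U''\Phi)'.$$
The right side has $\mathcal H$-norm at most $C(\|f\|_{\mathcal H}+I)$.

Test this equation with $\chi^2e^{2\kappa y}\bar\xi$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. On the support of $\chi$ we have $U\ge1/M$. Since $\operatorname{Re}\tilde\lambda\ge0$ and $|\lambda|$ is large, we obtain, using (4.9) for the cutoff terms,
$$|\lambda|\|\chi\xi\|_{\mathcal H}+|\lambda|^{1/2}\|\chi\xi'\|_{\mathcal H}\le C(\|f\|_{\mathcal H}+I).$$
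On $[2,\infty)$ use $w'=\tilde\lambda\xi-f$ and $Uw=\xi'+U''\Phi$. On $[0,2]$ use (4.9). This gives
$$\|w'\|_{\mathcal H}\le C(\|f\|_{\mathcal H}+I),\qquad\|w\|_{\mathcal H}\le C(|\lambda|^{-1/8}\|f\|_{\mathcal H}+I).$$
As $I\le\eta\|w\|_{\mathcal H}+C_\eta\|w\|_\infty$ for every $\eta>0$, the estimate follows.

*Invertibility.* The map $w\mapsto z=\phi'-m$ is an isomorphism from $V$ onto $\{z\in\mathcal H^2:z'(0)=0\}$. By (2.2), our operator is a compact perturbation of $z\mapsto\lambda E^{-1/2}z-z''$. The latter is invertible when $\operatorname{Re}\lambda>\kappa^2E^{1/2}$. So our operator has index zero, and it is injective. ∎

## 5. Variable coefficients

Fix $\gamma\ge1$ and write $\lambda=\gamma+ik$, $k\in\mathbb R$. For a symbol $p(x,k)$ whose values are operators between Hilbert spaces, define
$$\operatorname{Op}(p)f=\frac1{2\pi}\int e^{ikx}p(x,k)\hat f(k)\,dk,\qquad \widehat{\operatorname{Op}'(p)f}(k)=\int e^{-ikx}p(x,k)f(x)\,dx.$$

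**Lemma 5.1.** *The following $L^2$ bounds hold for both $\operatorname{Op}(p)$ and $\operatorname{Op}'(p)$.*

*(i) If $\|\partial_k^jp\|\le|\lambda|^{-1/8-j}$ for $j\le2$, the norm is at most $C\gamma^{-1/8}$.*

*(ii) If $\|\partial_k^jp\|\le|\lambda|^{-j}$ and $\|\partial_x\partial_k^jp\|\le|\lambda|^{7/8-j}$ for $j\le2$, the norm is at most $C$.*

**Proof.** By taking adjoints and rescaling $x$, it suffices to treat $\operatorname{Op}(p)$ with $\gamma=1$. Take a dyadic partition $1=\sum_{n\ge0}\chi_n(k)$, and put $T_n=\operatorname{Op}(p\chi_n)$.

Two integrations by parts bound the kernel of $T_n$ by $C2^n(1+2^n|x-x'|)^{-2}$, with an extra factor $2^{-n/8}$ in case (i). Schur's test proves (i).

In case (ii), apply the same kernel bound to the terms in
$$(1+\partial_x)T_n=\operatorname{Op}\big((\lambda p+p_x)\chi_n\big),\qquad T_n=(1+\partial_x)\operatorname{Op}(p\chi_n/\lambda)-\operatorname{Op}(p_x\chi_n/\lambda).$$
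Using the first identity for $l\ge n$ and the second for $l<n$, we get $\|\chi_l(-i\partial_x)T_n\|\le C2^{-|l-n|/8}$. Almost orthogonality proves (ii). ∎

Let $H^s_\gamma=e^{\gamma x}H^s(\mathbb R)$ and $L^2_\gamma=H^0_\gamma$. Define
$$\|w\|_X=\|w\|_{L^2_\gamma V}+\big\||\lambda|^{1/8}\widehat{e^{-\gamma x}w}\big\|_{L^2\mathcal H}.$$

**Proposition 5.2.** *There are $\gamma_0$ and $C$ such that the following holds for all $\gamma\ge\gamma_0$. Let $\omega:\mathbb R\to\mathcal P_M$ be $M$-Lipschitz into $\mathcal H$, with $\gamma\,\omega(x,0)_-^4\le\varepsilon_0$ for all $x$. Put $B(x)=\mathcal B(\omega(x))$ and $\mathcal L=B\partial_x-\partial_y$.*

*(a) For $f\in L^2_\gamma\mathcal H$, the equation $\mathcal Lw=f$ has a unique distributional solution $w\in L^2_\gamma V$, and $\|w\|_X\le C\|f\|_{L^2_\gamma\mathcal H}$.*

*(b) If all derivatives of $B$ are bounded and $f\in H^\infty_\gamma\mathcal H$, then $w\in H^\infty_\gamma V$.*

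*(c) If $\omega(a,0)\ge0$ at a point $a$, then*
$$\|1_{x<a}w\|_{L^2_\gamma V}+\gamma^{1/8}\|1_{x<a}w\|_{L^2_\gamma\mathcal H}\le C\|1_{x<a}f\|_{L^2_\gamma\mathcal H}.$$

**Proof.** In (a) and (b) we conjugate by $e^{\gamma x}$, so that $\mathcal L=B(\partial_x+\gamma)-\partial_y$ acts on unweighted spaces.

(a) Let $R(x,k)=(\lambda B(x)-\partial_y)^{-1}$. Proposition 4.1 and the identity $\lambda BR=1+\partial_yR$ give
$$\|R\|_{\mathcal H\to V}+|\lambda|^{1/8}\|R\|_{\mathcal H\to\mathcal H}+|\lambda|\|BR\|_{\mathcal H\to\mathcal H}\le C.$$
Also $\partial_kR=-iRBR$ and $\partial_xR=-\lambda RB_xR$. So each $k$-derivative gains $|\lambda|^{-1}$, and an $x$-derivative costs $|\lambda|^{7/8}$. Thus Lemma 5.1(ii) applies to $R:\mathcal H\to V$ and to $|\lambda|^{1/8}R:\mathcal H\to\mathcal H$.

For existence, note that
$$\mathcal L\operatorname{Op}(R)=1-\operatorname{Op}(\lambda BR\,B_xR).$$
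The last operator has norm at most $C\gamma^{-1/8}$, by Lemma 5.1(i). So $\mathcal L$ has a right inverse for large $\gamma$.

For the estimate, take $w\in C_c^\infty(\mathbb R;V)$. On $V$ we have $\lambda RB=1+R\partial_y$, and hence $\partial_x(RB)=-RB_xR\,\partial_y$. An integration by parts gives
$$w=\operatorname{Op}'(R)\mathcal Lw-\operatorname{Op}'(RB_xR)\,w_y.$$
Lemma 5.1 yields $\|w\|_X\le C\|\mathcal Lw\|_{L^2\mathcal H}+C\gamma^{-1/8}\|w\|_X$, and we absorb the last term. Since $B$ is Lipschitz, Friedrichs' mollifier lemma extends the estimate to all $w\in L^2V$ with $\mathcal Lw\in L^2\mathcal H$. This also proves uniqueness.

(b) Suppose $w\in H^sV$, and put $z=\partial_x^sw$. Then $\mathcal Lz+sB_xz\in H^1\mathcal H$. Let $J=(1+h\partial_x)^{-1}$ and $D_h=\partial_xJ$. From $[D_h,B]=JB_xJ$ we get
$$\mathcal LD_hz=D_h\mathcal Lz-JB_x(D_hz+\gamma Jz).$$
By (a), $\|D_hz\|_X\le C'(1+\|D_hz\|_{L^2\mathcal H})$ with $C'$ independent of $h$. Splitting frequencies gives $\|D_hz\|_{L^2\mathcal H}\le\eta\|D_hz\|_X+C_\eta\|z\|_{L^2\mathcal H}$. So $D_hz$ is bounded in $X$ as $h\to0$, and $w\in H^{s+1}V$.

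(c) First let $w\in H^1_\gamma V$. Replace $\omega(x)$ by $\omega(\min(x,a))$, which does not change $\mathcal Lw$ for $x<a$. By (a), it suffices to show that $\mathcal L^{-1}g$ vanishes for $x<a$ whenever $g$ does.

Since $\omega(a,0)\ge0$, Proposition 4.1 shows that $(\lambda B(a)-\partial_y)^{-1}$ is bounded and holomorphic on the whole half-plane $\operatorname{Re}\lambda\ge\gamma$. By the Paley–Wiener theorem, the solution of $B(a)z_x-z_y=g$ is supported in $x\ge a$. It therefore also solves $\mathcal Lz=g$, and so equals $\mathcal L^{-1}g$. The general case follows by mollification. ∎

## 6. The nonlinear problem

**Proposition 6.1.** *Given $M$ and $L$, there are $\varepsilon,\delta,C>0$ with the following property. Let $\omega_1\in C^\infty(\mathbb R;\mathcal H^\infty)$ be constant near $\pm\infty$, with*
$$\omega_1(x)\in\mathcal P_M,\qquad\|\omega_1\|_*\le M,\qquad\omega_1(x,0)\ge-\varepsilon,\qquad\omega_1(0,0)\ge0.$$
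*Let $F\in C^\infty(\mathbb R;\mathcal H^\infty)$ be real and supported in $[0,L+1]$. Put $N=1+\|\omega_1\|_{C^3(\mathbb R;\mathcal H)}$, and assume*
$$\Theta:=N^{17}\|F\|_{H^2(\mathbb R;\mathcal H^2)}\le\delta.$$
*Then there is a real $w\in C^\infty([0,L];\mathcal H^\infty)$, vanishing at $y=0$ and to infinite order at $x=0$, such that*
$$\mathcal N(\omega_1+w)=\mathcal N(\omega_1)-F,\qquad\|w\|_*\le C\Theta.$$

**Proof.** Fix $\zeta\in C_c^\infty((-1,L+1);[0,1])$ equal to $1$ on $[0,L]$. Put $w_0=0$ and $B_n=\mathcal B(\omega_1+\zeta w_n)$. Define $w_{n+1}$ by
$$B_n\partial_xw_{n+1}-\partial_yw_{n+1}=-F-(B_n-B_0)\partial_x\omega_1.\tag{6.1}$$
We prove by induction that
$$w_n\in H^\infty_\gamma V,\qquad w_n=0\text{ for }x\le0,\qquad\|\zeta w_n\|_{H^2\mathcal H}+\|\zeta w_n\|_*\le r.\tag{6.2}$$
Here $r=r(M)\le1$ is so small that (6.2) implies $\omega_1+\zeta w_n\in\mathcal P_{2M}$.

We first choose $\gamma=\gamma(M)$ large, and then $\varepsilon$ with $\gamma\varepsilon^4\le\varepsilon_0(2M)$. The wall value of $\omega_1+\zeta w_n$ is that of $\omega_1$. So if (6.2) holds up to index $n$, Proposition 5.2 provides $w_{n+1}$ and its first two properties. By uniqueness, $w_{n+1}$ is real.

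*Smallness.* For $j\le n$ we have $\|w_{j+1}\|_X\le C\|F\|_{L^2\mathcal H}+C\gamma^{-1/8}\|w_j\|_X$, with $C$ independent of $\gamma$. By the choice of $\gamma$,
$$\|w_{j+1}\|_X\le C\|F\|_{L^2\mathcal H}.\tag{6.3}$$

Now let constants depend on $\gamma$ and $L$. Put $a_j=\sum_{s\le2}\|\partial_x^sw_j\|_X$, and differentiate (6.1) up to twice. The coefficient $\partial_xB_j$ is bounded. The coefficient $\partial_x^2B_j$ is the sum of a term of size $CN$ in $L^\infty$ and a term of size $C$ in $L^2$. Using $H^1\subset L^\infty$, we get
$$a_{j+1}\le C\|F\|_{H^2\mathcal H}+CN\big(\|w_j\|_{H^2_\gamma\mathcal H}+\|w_{j+1}\|_{H^2_\gamma\mathcal H}\big).$$
The gain of $1/8$ of a derivative gives
$$\|w_j\|_{H^2_\gamma\mathcal H}\le\eta a_j+C\eta^{-16}\|w_j\|_{L^2_\gamma\mathcal H}.$$
Take $\eta=c/N$ and use (6.3). Then $a_{j+1}\le\frac12a_j+C\Theta$, so $a_{j+1}\le C\Theta$. In particular, $w_{j+1}$ is $O(\Theta)$ in $C^1([-1,L+1];\mathcal H^1)$.

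At each $x\in[-1,L+1]$, equations (6.1) and (2.3) give
$$\|w_{j+1}\|_{\mathcal H^{i+1}}\le C(\Theta+\|w_j\|_{\mathcal H^i})\qquad(i=1,2).$$
Using this for all $j\le n$, first with $i=1$ and then with $i=2$, gives $\|w_{n+1}\|_{\mathcal H^3}\le C\Theta$. For small $\delta$ this closes the induction.

*Convergence.* The difference $z_n=w_{n+1}-w_n$ satisfies
$$B_n\partial_xz_n-\partial_yz_n=-(B_n-B_{n-1})\,\partial_x(\omega_1+w_n).$$
For small $\delta$, $\|\partial_xw_n\|_{\mathcal H}\le1$ on the support of $\zeta$. Hence, by the choice of $\gamma$,
$$\|z_n\|_X\le C(M)\gamma^{-1/8}\|z_{n-1}\|_X\le\tfrac12\|z_{n-1}\|_X.$$
So $w_n$ converges in $X$ to some $w$.

*Smoothness.* The $w_n$ are bounded in $C^1([-1,L+1];\mathcal H)$. Apply Moser's product and composition inequalities to the $s$-th derivative of (6.1). They give
$$\|\partial_x^sw_{n+1}\|_X\le C_s\big(1+\|w_n\|_{H^s_\gamma\mathcal H}+\|w_{n+1}\|_{H^s_\gamma\mathcal H}\big),$$
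with $C_s$ independent of $n$. Interpolating as above,
$$\|\partial_x^sw_{n+1}\|_X\le\tfrac12\|\partial_x^sw_n\|_X+C_s'.$$
Thus $w\in H^\infty_\gamma V$. On $[0,L]$, the limit of (6.1) is the required equation. Solving it for $w_y$ and using (2.3) inductively gives $w\in C^\infty([0,L];\mathcal H^j)$ for every $j$. ∎

## 7. Proofs of the theorems

Fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$.

### Proof of Theorem 2

(a) Extend $\omega_0$ smoothly to a neighbourhood of $[0,L]$. Compose it with a smooth map $\beta:\mathbb R\to[-\eta,L+\eta]$ that is the identity on $[0,L]$, is constant near $\pm\infty$, and has $0\le\beta'\le1$. Call the result $\omega_0$ again.

For some $M$ independent of small $\eta$, this extension takes values in $\mathcal P_{M/2}$ and has $\|\omega_0\|_*\le M/2$. Its wall value is at least $-C\eta$. Fix $\eta$ so that this is at least $-\varepsilon/2$, with $\varepsilon$ from Proposition 6.1.

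Extend $g=\tau-\tau_0$ to a smooth function supported in $[0,L+1]$, with comparable $C^3$ norm. Put
$$\omega_1=\omega_0+g(x)\chi(y),\qquad F=\mathcal N(\omega_1)-\mathcal N(\omega_0).$$
Then $\|F\|_{H^2\mathcal H^2}\le C\|g\|_{C^3}$. If $\|g\|_{C^3}$ is small, Proposition 6.1 applies, and $\omega=\omega_1+w$ is the required solution.

(b) Put $g=\tilde\tau-\tau$ and $w=\tilde\omega-\omega-g(x)\chi(y)$, which takes values in $V$. Subtracting the two equations (2.1) gives, on $[0,L]$,
$$\|\mathcal B(\omega)w_x-w_y\|_{\mathcal H}\le C(M)\big(\|w\|_{\mathcal H}+|g|+|g'|\big).$$
Extend $\omega$ by constants outside $[0,L]$. Extend $w$ by $(1+x)_+w(0)$ for $x<0$, and by $(1+L-x)_+w(L)$ for $x>L$.

Choose $\gamma$ large. Then choose $r$ so small that $\omega(x)\in\mathcal P_M$ and $\gamma\tau_-^4\le\varepsilon_0$; this is possible because $\tau_-\le Cr$. Apply Proposition 5.2(c) with $a=L$. The factor $\gamma^{1/8}$ absorbs the term $\|w\|_{\mathcal H}$, and the estimate follows. ∎

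### Proof of Theorem 3

We prove a slightly more general statement.

**Lemma 7.1.** *Let $\omega$ be smooth near $x=0$ with values in $\mathcal H^\infty$. Suppose that $\omega(0)$ is the vorticity of a forward profile, and that $\mathcal N(\omega)$ vanishes to infinite order at $x=0$. Then on some interval $[0,\eta]$ there is a smooth solution with the same wall shear as $\omega$ and the same Taylor series at $x=0$.*

**Proof.** Let $\beta$ be smooth, equal to the identity on $[-2,2]$, and constant near $\pm\infty$. Put
$$\omega_1(x)=\omega\big(\eta\beta(x/\eta)\big),\qquad F=1_{x>0}\,\chi(x/\eta)\,\mathcal N(\omega).$$
As $\eta\to0$, we have $\omega_1(x)\in\mathcal P_M$ and $\|\omega_1\|_*\le M$ with $M$ fixed. Also $\omega_1(x,0)\ge-C\eta$ and $N\le C\eta^{-2}$.

The function $F$ is smooth, and $\|F\|_{H^2\mathcal H^2}=O(\eta^j)$ for every $j$. So $\Theta\to0$, and Proposition 6.1 with $L=1$ applies for small $\eta$. On $[0,\eta]$ we get $\mathcal N(\omega+w)=0$. ∎

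For Theorem 3, extend the vorticity $\omega$ smoothly to $x>0$ and add $(\tau(x)-\omega(x,0))\chi(y)$. This correction vanishes for $x\le0$. Apply Lemma 7.1 and glue at $x=0$. ∎

### Proof of Theorem 1

*A solution with zero wall shear.* Choose a smooth $\psi_0$ equal to $y^3/6$ on $[0,1]$ and affine on $[2,\infty)$, with $\psi_0'>0$ for $y>0$. Seek a formal solution $\sum_j x^j\psi_j(y)$ of
$$\psi_y\psi_{xy}-\psi_x\psi_{yy}=\psi_{yyy}-1.$$
The coefficient of $x^j$ reads $(j+1)(\psi_0'\psi_{j+1}'-\psi_0''\psi_{j+1})=r_j$, where
$$r_j=\psi_j'''-\delta_{j0}-\sum_{i=1}^j(j+1-i)\big(\psi_i'\psi_{j+1-i}'-\psi_i''\psi_{j+1-i}\big).$$
Take
$$\psi_{j+1}=\frac{\psi_0'}{j+1}\int_0^y\frac{r_j}{\psi_0'^2}.$$
By induction, $r_j$ and $\psi_{j+1}$ vanish on $[0,1]$. On $[2,\infty)$, $r_j$ is constant and $\psi_{j+1}$ is affine.

Borel's lemma gives a flow near $x=0$ with this Taylor series, whose stream function is affine in $y\ge2$. The equation on $y\ge2$ shows that $u_Eu_E'=-1$ to infinite order. So this flow solves (P) to infinite order at $x=0$, and its wall shear is identically zero.

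Lemma 7.1 now gives a smooth solution $u_0$ with zero wall shear on a short interval. After shrinking the interval, all its profiles are forward. By translation and the symmetry $u\mapsto u(\ell x,\sqrt\ell\,y)$, we may take the interval to be $[-1,L]$.

*Prescribing $\tau$.* Extend $\tau$ smoothly to $[-1,L]$ so that it vanishes near $-1$. For small $\nu>0$, Theorem 2 gives a smooth solution $u$, close to $u_0$, with wall shear $\nu\tau$. Then
$$\nu^{-2/3}u(x,\nu^{-1/3}y)$$
solves (P) and has wall shear $\tau$. The remaining assertions are invariant under this scaling. We verify them for $u$, and write $\tau$ for its wall shear.

*Geometry.* Since $u$ is close to $u_0$, there is $y_1>0$ such that $u_{yy}>0$ for $y\le y_1$, while $u>0$ and $\psi>0$ for $y\ge y_1$. In particular $p'>0$.

Write $\psi=y^2\Gamma$, where
$$\Gamma(x,y)=\int_0^1(1-t)\,u_y(x,ty)\,dt.$$
Then $\Gamma_y>0$ for $0\le y\le y_1$, and
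$$\Gamma(x,0)=\tau/2,\qquad\Gamma_y(x,0)=p'/6,\qquad\Gamma(x,y_1)>0.$$
Where $\tau\le0$, let $h(x)$ be the unique zero of $\Gamma(x,\cdot)$. Elsewhere put $h=0$. Then $h$ is continuous, it is positive exactly where $\tau<0$, and $\{\psi<0\}=\{0<y<h\}$. The implicit function theorem gives the smoothness of $h$ on $[x_s,x_r]$ and the slope $-3\tau'/p'$ at both ends.

Finally, $\psi$ is negative inside the bubble and zero on its boundary. So its negative level sets there are compact. By Sard's theorem, almost every one of them is a finite union of closed curves on which $(u,v)\ne0$. These curves are closed streamlines. ∎

## References

[AWXY] R. Alexandre, Y.-G. Wang, C.-J. Xu, T. Yang, *Well-posedness of the Prandtl equation in Sobolev spaces*, J. Amer. Math. Soc. 28 (2015).

[C] J. E. Carter, *Inverse solutions for laminar boundary-layer flows with separation and reattachment*, NASA TR R-447 (1975).

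[CM] D. Catherall, K. W. Mangler, *The integration of the two-dimensional laminar boundary-layer equations past the point of vanishing skin friction*, J. Fluid Mech. 26 (1966).

[DGIM] K. G. Duong, T.-E. Ghoul, S. Iyer, Y. Maekawa, *Boundary-layer separation beyond the square-root law*, arXiv:2610.01689.

[DM] A.-L. Dalibard, N. Masmoudi, *Separation for the stationary Prandtl equation*, Publ. Math. IHÉS 130 (2019).

[DMR1] A.-L. Dalibard, F. Marbach, J. Rax, *Nonlinear forward-backward problems*, arXiv:2510.01732.

[DMR2] A.-L. Dalibard, F. Marbach, J. Rax, *Linear and nonlinear parabolic forward-backward problems*, arXiv:2203.11067.

[G] S. Goldstein, *On laminar boundary-layer flow near a position of separation*, Quart. J. Mech. Appl. Math. 1 (1948).

[IM1] S. Iyer, N. Masmoudi, *Reversal in the stationary Prandtl equations*, arXiv:2203.02845.

[IM2] S. Iyer, N. Masmoudi, *Higher regularity theory for a mixed-type parabolic equation*, arXiv:2212.08735.

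[Kh] N. V. Khusnutdinova, *Qualitative properties of separating flows in the Prandtl boundary layer*, Siberian Math. J. 42 (2001).

[KS] J. M. Klineberg, J. L. Steger, *On laminar boundary-layer separation*, AIAA Paper 74-94 (1974).

[KT] T. Kato, H. Tanabe, *On the abstract evolution equation*, Osaka Math. J. 14 (1962).

[MW] N. Masmoudi, T. K. Wong, *Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods*, Comm. Pure Appl. Math. 68 (2015).

[OS] O. A. Oleinik, V. N. Samokhin, *Mathematical Models in Boundary Layer Theory*, Chapman & Hall/CRC, 1999.

[SWZ] W. Shen, Y. Wang, Z. Zhang, *Boundary layer separation and local behavior for the steady Prandtl equation*, Adv. Math. 389 (2021).
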